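\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Ball}{{\mathbb B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calJ}{{\mathcal J}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\wt}{\tilde w}
\newcommand{\at}{\tilde a}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title{A Limiting Absorption Principle for $L^p$ potentials beyond the Stein--Tomas exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $H=-\Delta+V$ on $\R^d$, $d\ge3$, and write $R_V(z)=(H-z)^{-1}$. In the form given to it by Agmon and H\"ormander, the limiting absorption principle at an energy $E>0$ is the estimate
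\begin{equation}\label{eq:LA}
\sup_{0<\eps\le1}\|R_V(E\pm i\eps)\|_{B\to B^*}<\infty .
\end{equation}
Here, with $D_0=\{|x|\le 1\}$ and $D_j=\{2^{j-1}<|x|\le2^j\}$,
\[
\|f\|_B=\sum_{j\ge0}2^{j/2}\|f\|_{L^2(D_j)},\qquad
\|u\|_{B^*}=\sup_{R\ge1}R^{-\frac12}\|u\|_{L^2(|x|<R)}.
\]
For $|V(x)|\les(1+|x|)^{-1-}$ this is classical, see \cite{Ag}, \cite{Ho}. Goldberg and Schlag~\cite{GS} brought the Stein--Tomas theorem into the problem and obtained an $L^{4/3}\to L^4$ version of~\eqref{eq:LA} for $V\in L^{3/2}\cap L^{3/2+}(\R^3)$. By the subsequent work of Ionescu and Schlag~\cite{IS} and of Koch and Tataru~\cite{KT}, the bound~\eqref{eq:LA} holds at every $E>0$ if $V\in L^p$ with $\frac d2\le p\le\frac{d+1}2$.

Both the method and the conclusion stop at $p=\frac{d+1}2$. For larger $p$, Knapp's example shows that $V$ need not be a bounded perturbation relative to the free resolvent, at any energy. Moreover, Ionescu and Jerison~\cite{IJ} found a potential with a positive eigenvalue which lies in $L^p$ for all $p>\frac{d+1}2$, see also~\cite{FS}. The question of how much singular spectrum can occur in this range is raised in~\cite{IS}. As far as we know, there has been no resolvent bound of the type~\eqref{eq:LA} for general $V\in L^p$, for any $p>\frac{d+1}2$. We show that the limiting absorption principle does continue past the Stein--Tomas exponent, outside a set of energies whose dimension tends to zero as $p\downarrow\frac{d+1}2$.

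\begin{theorem}\label{thm:main}
Let $d\ge3$ and
\begin{equation}\label{eq:range}
p=\frac{d+1}2+\delta,\qquad 0<\delta<\frac2{d^2+3d+4}.
\end{equation}
Let $V\in L^{d/2}(\R^d)+L^p(\R^d)$ be real-valued. Then there is a Borel set $\calS\subset(0,\infty)$ of Hausdorff dimension at most $p\delta$ such that, for all $E\in(0,\infty)\setminus\calS$ and $\frac{4p}{d-1}\le q\le\frac{2d}{d-2}$,
\begin{equation}\label{eq:main}
\sup_{0<\eps\le1}\|R_V(E\pm i\eps)\|_{L^{q'}+B\,\to\,L^q\cap B^*}<\infty .
\end{equation}
In particular, the singular part of the spectral measure of $H$ on $(0,\infty)$ is carried by $\calS$.
\end{theorem}

The operator $H$ is the form sum, with form domain $H^1$. No smallness, smoothness, symmetry or pointwise decay of $V$ is assumed. In three dimensions the theorem covers $2<p<\frac{23}{11}$, and one may take $q=2p$, which tends to the exponent $4$ of~\cite{GS} as $p\downarrow2$. The next result shows that $\calS$ can have positive dimension, and that~\eqref{eq:LA} can fail everywhere once $p$ is a little larger.

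\begin{prop}\label{prop:ex}
Let $d\ge3$. In each of the following cases there is a smooth real-valued $V$, tending to zero at infinity and of arbitrarily small $L^p$ norm, with the stated property.

\noindent
1. If $p=\frac{d+1}2+\delta$ with $0<\delta<\frac13$, then \eqref{eq:LA} fails on a set of energies of Hausdorff dimension at least $\frac{2\delta}{1+\delta}$.

\noindent
2. If $p>\frac{d+2}2$, then \eqref{eq:LA} fails at every $E>0$.
\end{prop}

Thus for $d=3$ the largest possible dimension of the exceptional set lies between $\frac{2\delta}{1+\delta}$ and $2\delta+\delta^2$, so that Theorem~\ref{thm:main} is sharp to first order in $\delta$. In every dimension $d\ge3$, the critical exponent for the validity of~\eqref{eq:LA} at almost every energy lies in $(\frac{d+1}2,\frac{d+2}2]$. We do not determine this exponent, and we do not claim that~\eqref{eq:range} is optimal. Nor do we decide whether $\calS$ can carry singular continuous spectrum.

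The closest earlier results are one-dimensional. There, Christ and Kiselev~\cite{CK1} and Remling~\cite{Re} control the solutions for slowly decaying potentials outside a small set of energies, and Remling's dimension bound is attained~\cite{KR}. In higher dimensions, results for potentials which are not short range have used additional structure, see the survey~\cite{DK}, or randomness, see \cite{Bo}, \cite{CM}. Becker and Yang~\cite{BY} recently disproved Simon's conjectured extension of the one-dimensional $L^2$ theory by means of potentials which act as lenses.

Lenses are also the main difficulty here. A potential of size $L^{-1}$ on a tube of dimensions $L\times\sqrt L\times\dots\times\sqrt L$ can refocus a beam, and an $L^p$ potential can contain $L^\delta$ such tubes. Hence solutions need not resemble free waves, compare Yafaev's example~\cite{Ya}, and we do not use the resolvent identity. Instead we estimate the flux of a solution through hyperplanes. The flux is unaffected by exact forward scattering, so it obeys an identity with a null structure. Scattering through an angle is controlled by Tao's bilinear restriction theorem~\cite{Ta}. The only remaining term is backscattering. It involves the Fourier transform of $V$ near the sphere $|\xi|=2\sqrt E$, and this can be large only for few~$E$.

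Several tools are borrowed. Partitions of equal mass come from Christ and Kiselev~\cite{CK2}, approximation by piecewise free waves is modelled on the atomic spaces of Koch and Tataru~\cite{KT2}, and the Whitney decomposition is that of Tao, Vargas and Vega~\cite{TVV}. The compactness argument follows the scheme of \cite{Ag}, \cite{IS}.

The paper has four more sections. Section~\ref{sec:free} contains linear and bilinear estimates for the free equation with a source too large for the Stein--Tomas theorem. Section~\ref{sec:back} treats backscattering and produces the exceptional set. Theorem~\ref{thm:main} is proved in Section~\ref{sec:perturb}, and Proposition~\ref{prop:ex} in Section~\ref{sec:ex}.

\section{The free equation}\label{sec:free}

Assume \eqref{eq:range} and fix $k>0$. Constants may depend on $d,p,k$. Put $n=d-1$, $2^*=\frac{2d}{d-2}$, $2_*=\frac{2d}{d+2}$, and
\[
r=\frac{4p}{d-1},\quad s=\frac{4p}{d+3},\quad r_0=\frac{2(d+1)}{d-1},\quad
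\frac1{\sigma^\sharp}=\frac1\sigma-\frac2{d+1},\quad \rho=s^\sharp .
\]
One checks that
\begin{equation}\label{eq:exp}
\frac1s=\frac1p+\frac1r,\qquad 2_*<r'<s<\frac{2d}{d+1},\qquad 2<s'<r_0<r<\min(\rho,2^*).
\end{equation}
Given a unit vector $e$, write $x=(t,y)$ with $t=x\cdot e$, $y\in\R^n$, and dually $\xi=(\xi_1,\eta)$. For an interval $I$ we also denote the slab $I\times\R^n$ by $I$. Let $\Ball=\{|\eta|\le\frac45k\}$, and let $\chi\in C_c^\infty(\{|\eta|<k\})$ be real, radial, and equal to $1$ on $\Ball$. Set $\omega(\eta)=\sqrt{k^2-|\eta|^2}$. We use $\chi$ and $\omega$ also for the corresponding multipliers in $y$, and define
\[
U(t)=e^{it\omega}\chi,\qquad \calD h(t)=\int_{-\infty}^tU(t-t')h(t')\,dt'.
\]
A \emph{free wave} is a function $U(t)\varphi$ with $\varphi\in L^2(\R^n)$ and $\operatorname{supp}\hat\varphi\subset\Ball$. We use four known results.

\smallskip\noindent
(A) By the Stein--Tomas theorem~\cite{St} and Bernstein's inequality, $\|U(t)\varphi\|_{L^q(\R^d)}\les\|\varphi\|_2$ for $q\ge r_0$. Hence $\calD:L^1_tL^2_y\to L^q$ for these $q$.

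\smallskip\noindent
(B) By Guti\'errez~\cite{Gu}, $R_0(k^2+i0):L^\sigma\to L^{\sigma^\sharp}$ if $\sigma<\frac{2d}{d+1}$ and $\sigma^\sharp>\frac{2d}{d-1}$.

\smallskip\noindent
(C) Let $\tau,\tau'$ be cubes of side $\theta\le1$ with $\theta\le\operatorname{dist}(\tau,\tau')\les\theta$. If $\hat\varphi$, $\hat\psi$ are supported in $\tau\cap\Ball$, $\tau'\cap\Ball$, then for $q>\frac{d+2}d$
\[
\|U(t)\varphi\cdot U(t)\psi\|_{L^q(\R^d)}\les\theta^{-2\beta(q)}\|\varphi\|_2\|\psi\|_2,\qquad\beta(q)=\frac{d+1}{2q}-\frac n2 .
\]
This is Tao's theorem for elliptic surfaces (\cite{Ta}, Section~9; see also~\cite{Le}) after the parabolic rescaling of~\cite{TVV}.

\smallskip\noindent
(D) Let $\varphi_\tau$ be the Fourier restrictions of $\varphi$ to the cubes of a grid. Then $\|(\sum_\tau|\varphi_\tau|^2)^{1/2}\|_q\les\|\varphi\|_q$ for $2\le q<\infty$, see \cite{RF}, \cite{Jo}.

\smallskip
Call a smooth function $b(\xi)$ \emph{tame} if $\eta$ is bounded on its support and $b$ and all its derivatives are $O((1+|\xi_1|)^{-1})$. By the Hausdorff--Young inequality, the kernel of $b(D)$ times any polynomial is in $L^q$ for $2\le q<\infty$. So the kernel is in $L^q$ for $1\le q<\infty$, and $b(D):L^\sigma\to L^q$ whenever $1<\sigma\le q<\infty$.

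\begin{lemma}\label{lem:D}
For all $\sigma$ near $s$, the operator $\calD$ is bounded from $L^\sigma$ to $L^{\sigma^\sharp}$.
\end{lemma}
\begin{proof}
The multiplier of $\calD$ is $-i\chi(\eta)(\xi_1-\omega-i0)^{-1}$. Split it with a smooth cut-off to a small neighborhood of $\xi_1=\omega$. The near part is a $C_c^\infty$ function times $(|\xi|^2-k^2-i0)^{-1}$, and (B) applies by~\eqref{eq:exp}. The other part is tame.
\end{proof}

A \emph{wave} in the direction $e$ is a function $w\in L^2(\R^d)\cap C(\R;L^2_y)$, with $y$-frequencies in $\Ball$, such that $\partial_tw-i\omega w=h_1+h_2$ with $h_1\in L^s$, $h_2\in L^1_tL^2_y$. Its norm is
\[
\|w\|_\calW=\sup_t\|w(t)\|_2+\inf\big(\|h_1\|_s+\|h_2\|_{L^1_tL^2_y}\big).
\]
Since $s>r_0'$, the first term is not controlled by the second. Together they give a Strichartz estimate with a loss.

\begin{lemma}\label{lem:str}
Every wave satisfies $\|w\|_q\les\|w\|_\calW$ for $r\le q\le\infty$.
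\end{lemma}
\begin{proof}
Let $\|w\|_\calW<1$. Then $|w|\les1$ by Bernstein's inequality, so it suffices to take $q=r$. We work on $|t|\le T$, with constants independent of $T$. Choose $s_-<s<s_+$ to which Lemma~\ref{lem:D} applies. For dyadic $\lambda\les1$ put
\[
A=\lambda^{-r_0},\quad\mu=\lambda A^{-\frac2{d+1}}=\lambda^{r/s},\quad
\Phi_\lambda=\min\big((|h_1|/\mu)^{s_-},(|h_1|/\mu)^{s_+}\big).
\]
Cut $[-T,T]$ into at most $1+A^{-1}\int\Phi_\lambda$ intervals $I$ with $\int_I\Phi_\lambda\le A$. On $I$, Duhamel's formula writes $w$ as a free wave plus $\calD(\one_Ih_2)+\calD h_-+\calD h_+$, where $h_-$ and $h_+$ are the parts of $\one_Ih_1$ of size $\ge\mu$ and $<\mu$. The first two terms are $O(1)$ in $L^{r_0}$ by (A), and
\[
\|\calD h_\pm\|_{s_\pm^\sharp}\les\mu A^{1/s_\pm}=\lambda A^{1/s_\pm^\sharp}.
\]
By Chebyshev's inequality $|\{|w|>\lambda\}\cap I|\les A$. Thus $|\{|w|>\lambda\}|\les\lambda^{-r_0}+\int\Phi_\lambda$. Multiply by $\lambda^r=\mu^s$ and sum, using $r>r_0$ and $\sum_\lambda\mu^s\Phi_\lambda\les|h_1|^s$.
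\end{proof}

To estimate products we reduce to free waves. Let $w,\wt$ be waves in the same direction, of norm less than $1$, and fix $T$. On $[-T,T]$ consider the measure with density
\[
\|h_1(t)\|_s^s+\|h_2(t)\|_2+\|\tilde h_1(t)\|_s^s+\|\tilde h_2(t)\|_2+T^{-1}.
\]
Repeated bisection gives nested partitions $\calP_m$, $m\ge0$, into $2^m$ intervals of measure $O(2^{-m})$. Let $w_m$ be equal, on each $I\in\calP_m$, to the free wave which agrees with $w$ at the left endpoint of $I$. Put $w_{-1}=0$, and define $\wt_m$ likewise. Since the intervals shrink, $w_m\to w$ in $L^2_y$ uniformly for $|t|\le T$. Norms of these functions are taken over $|t|\le T$.

\begin{lemma}\label{lem:approx}
One has $\|w_m-w_{m-1}\|_\rho\les2^{-\frac{2m}{d+1}}$ and $\|w_m\|_r\les1+m$.
\end{lemma}
\begin{proof}
On $I\in\calP_m$ one has $w-w_m=\calD(\one_I(h_1+h_2))$, which is $O(2^{-m/s})$ in $L^\rho$. Summing in $\ell^\rho$ gives $\|w-w_m\|_\rho\les2^{m/\rho-m/s}=2^{-2m/(d+1)}$. This proves the first bound for $m\ge1$, and the case $m=0$ is (A). By (A), also $\|w_m-w_{m-1}\|_{r_0}\les2^{m/r_0}$. With $L=2^{m/\delta}$, these two bounds read $\|w_m-w_{m-1}\|_q\les L^{p/q-n/4}$ for $q=\rho$ and $q=r_0$. The same then holds for $q=r$, where the exponent vanishes.
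\end{proof}

Bilinear expressions in $w,\wt$ can now be expanded by means of
\begin{equation}\label{eq:tel}
w\otimes\wt=\sum_{m\ge0}\big[(w_m-w_{m-1})\otimes\wt_m+w_{m-1}\otimes(\wt_m-\wt_{m-1})\big].
\end{equation}
By Bernstein's inequality, the corresponding series for $w\wt$ and for $\nabla_y(w\overline{\wt})$ converge in $L^{p'}(|t|\le T)$. Up to the order of the factors, each term in~\eqref{eq:tel} is a pair $(a,\at)$ of functions which are free waves on every $I\in\calP_m$ and satisfy
\begin{equation}\label{eq:pair}
\sup_t\big(\|a(t)\|_2+\|\at(t)\|_2\big)\les1,\qquad\|a\|_\rho\les2^{-\frac{2m}{d+1}},\qquad\|\at\|_r\les1+m .
\end{equation}

We decompose such a pair in frequency. Throughout, $\theta\le1$ is dyadic. Two dyadic cubes of equal size are \emph{close} if their closures meet. For $I\in\calP_m$ let $\theta_I$ be the least $\theta$ with $\theta^2|I|\ge1$, or $\theta_I=1$ if $|I|<1$. For $\theta\ge\theta_I$ let $\calT_\theta(I)$ consist of the pairs $(\tau,\tau')$ of dyadic cubes of side $\theta$ meeting $\Ball$ such that
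\begin{itemize}
\item[(i)] either $\theta=1$, or the parents of $\tau$ and $\tau'$ are close, and
\item[(ii)] either $\theta=\theta_I$, or $\tau$ and $\tau'$ are not close.
\end{itemize}
For $\theta<\theta_I$ the set $\calT_\theta(I)$ is empty. The products $\tau\times\tau'$ tile $\Ball\times\Ball$, and each cube has $O(1)$ partners. Let $a_{I,\tau}$ be the Fourier restriction to $\tau$ of the free wave on $\R^d$ which equals $a$ on $I$. With $\gamma_{I,\theta}(t)=(1+\theta^2\operatorname{dist}(t,I))^{-4d}$, define
\begin{align*}
G_\theta(q)&=\Big\|\sum_{I\in\calP_m}\one_I\sum_{\calT_\theta(I)}|a_{I,\tau}\at_{I,\tau'}|\Big\|_q,\\
G^*_\theta(q)&=\Big(\sum_{I\in\calP_m}\sum_{\calT_\theta(I)}\|\gamma_{I,\theta}\,a_{I,\tau}\at_{I,\tau'}\|_q^q\Big)^{1/q}\qquad(\theta<1).
\end{align*}
The upper bound on $\delta$ in~\eqref{eq:range} comes from the following lemma.

\begin{lemma}\label{lem:bil}
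There is $c>0$ such that, under \eqref{eq:pair}, both $G_\theta(p')$ and $G^*_\theta(p')$ are
\[
\les(1+m)\,\theta^{-2\delta}\min\big(2^m\theta^{2\delta},\,2^{-m}\theta^{-2\delta}\big)^c .
\]
\end{lemma}
\begin{proof}
Let $G$ denote either quantity, and put $L=2^{m/\delta}$. For $q>\frac{d+2}d$ and $(\tau,\tau')\in\calT_\theta(I)$ one has
\[
\|\gamma_{I,\theta}\,a_{I,\tau}\at_{I,\tau'}\|_q\les\theta^{-2\beta(q)}\|a_{I,\tau}(0)\|_2\|\at_{I,\tau'}(0)\|_2 .
\]
If the cubes are not close, this is (C). If they are close, then $\theta=\theta_I$ and $|I|<4\theta^{-2}$. In that case the bound follows from $\int\gamma_{I,\theta}^q\,dt\les\theta^{-2}$ and Bernstein's inequality in $y$. Summing over the cubes by Cauchy--Schwarz, and then over $I$, gives
\begin{equation}\label{eq:G1}
G(q)\les2^{m/q}\theta^{-2\beta(q)}=L^{\frac pq-\frac n2}(\theta^2L)^{-\beta(q)}.
\end{equation}

Next let $\frac1{q_1}=\frac1\rho+\frac1r$, so that $\frac p{q_1}=\frac n2-\frac{2\delta}{d+1}$ and $q_1>p'$. We claim that
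\begin{equation}\label{eq:G2}
G(q_1)\les\|a\|_\rho\|\at\|_r\les(1+m)L^{\frac p{q_1}-\frac n2}.
\end{equation}
For $G_\theta$ this follows from Cauchy--Schwarz, H\"older and (D). For $G_\theta^*$, note that $|I|\ge\theta^{-2}$ for each $I$ that contributes. On frequencies in $\tau\cap\Ball$ the operator $U(t)$ is convolution with a kernel of $L^1$ norm $O((1+\theta^2|t|)^n)$, as one sees by subtracting the linear part of $\omega$ and rescaling. Compare $a_{I,\tau}(t)$ for $t\notin I$ with its values on the nearest subinterval of $I$ of length $\theta^{-2}$. This gives
\[
\|\gamma_{I,\theta}^{1/2}a_{I,\tau}\|_{L^\rho(\R^d)}\les\|a_{I,\tau}\|_{L^\rho(I)},
\]
and similarly for $\at$ in $L^r$. By (D) and $\ell^2\subset\ell^\rho$, one has $\sum_{I,\tau}\|a_{I,\tau}\|_{L^\rho(I)}^\rho\les\|a\|_\rho^\rho$, and likewise for $\at$. H\"older's inequality now yields~\eqref{eq:G2}.

Since $\frac p{p'}-\frac n2=\delta$ and $\beta(p')=\frac\delta p$, the case $q=p'$ of \eqref{eq:G1} gives $G(p')\les\theta^{-2\delta}(\theta^2L)^{\delta/p'}$. This suffices if $\theta^2L\le1$. Otherwise take $\frac{d+2}d<q<p'$, write $\frac1{p'}=\frac\lambda q+\frac{1-\lambda}{q_1}$, and interpolate between \eqref{eq:G1} and~\eqref{eq:G2}:
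\[
G(p')\les(1+m)\,\theta^{-2\delta}(\theta^2L)^{\delta-\lambda\beta(q)}.
\]
As $q\downarrow\frac{d+2}d$ one has $\beta(q)\to\frac1{d+2}$ and
\[
\lambda\beta(q)\to\frac{(d+3)\,\delta}{d+1+(d^2+3d+4)\delta}.
\]
By~\eqref{eq:range} this limit exceeds $\delta$. Since $(\theta^2L)^\delta=2^m\theta^{2\delta}$, the lemma follows.
\end{proof}

The first consequence is a null form estimate. It would be false without the derivative, even for free waves.

\begin{prop}\label{prop:null}
Any two waves in the same direction satisfy
\[
\|\nabla_y(w\overline{\wt})\|_{p'}\les\|w\|_\calW\|\wt\|_\calW .
\]
\end{prop}
\begin{proof}
Apply \eqref{eq:tel}. The function $\sum_I\one_I\sum_{\calT_\theta(I)}a_{I,\tau}\overline{\at_{I,\tau'}}$ has $y$-frequencies of size $O(\theta)$, so its $y$-gradient is $O(\theta G_\theta(p'))$ in $L^{p'}$. By Lemma~\ref{lem:bil} the sum over $m$ and $\theta$ is $\les\sum_\theta\theta^{1-2\delta}\log(2/\theta)\les1$. Finally let $T\to\infty$.
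\end{proof}

\section{Backscattering}\label{sec:back}

This section estimates $\int Vw\wt$. In the absence of a complex conjugate there is no null structure, and the factor $\theta^{-2\delta}$ in Lemma~\ref{lem:bil} must be compensated by the choice of $k$.

Write $V=V_a+V_b$ with real $V_a\in L^p$ and $V_b\in L^{d/2}$. Let $V_j$ be the restriction of $V_a$ to the set where $|x|+|V_a(x)|>R_j$, with $R_j\to\infty$ so fast that $\sum_j\|V_j\|_p^p<\infty$. Fix a finite set $\calE=-\calE$ of unit vectors which comes within $\frac1{100}$ of every unit vector.

Let $k$ range over an interval $[k_0,2k_0)$. For $\theta<1$ let $k_\theta$ be the largest point of $k_0+\theta^2\mathbb Z$ not exceeding $k$. Let $\nu$ run through a maximal $\theta$-separated set of unit vectors, and consider the regions
\[
Q_{\theta,k_\theta,\nu}=\{\xi:\ |\xi\cdot\nu-2k_\theta|\le C_0\theta^2,\ \ |\xi-(\xi\cdot\nu)\nu|\le C_0\theta\}.
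\]
If $|\xi|=|\xi'|=k$ and $|\xi-\xi'|\les\theta$, then $|\xi+\xi'|^2=4k^2-O(\theta^2)$. Consequently, if $C_0=C_0(d,k_0)$ is large, each product $a_{I,\tau}\at_{I,\tau'}$ with $(\tau,\tau')\in\calT_\theta(I)$ has Fourier support inside one of these regions. For fixed $I$, each $\nu$ is needed for $O(1)$ pairs only.

Let $P_{\theta,k_\theta,\nu}$ be a multiplier whose symbol, an affine image of a fixed bump function, equals $1$ on $-Q_{\theta,k_\theta,\nu}$ and is supported in the concentric double of this set. Define
\[
[W]_{\theta,k}=\Big(\sum_\nu\|P_{\theta,k_\theta,\nu}W\|_p^p\Big)^{1/p}.
\]
For fixed $\theta$ the symbols have bounded overlap as $k_\theta$ and $\nu$ vary, and the kernels are bounded in $L^1$. Since $p\ge2$, interpolation between $L^2$ and $L^\infty$ gives
\begin{equation}\label{eq:orth}
\sum_{k_\theta}[W]_{\theta,k_\theta}^p\les\|W\|_p^p .
\end{equation}

The slabs of Section~\ref{sec:free} depend on the waves, so we compare them with a fixed family. For each $j$ and $e\in\calE$ choose nested partitions $\calJ_l^{j,e}$, $l\ge0$, of $\R^d$ into $2^l$ slabs with normal $e$, each carrying the same share of $\int|V_j|^p$. Set
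\[
Z_\theta(k)=\sum_j\sum_{e,e'\in\calE}\ \sum_{l,l'\ge0}\frac1{(1+l)^2(1+l')^2}\sum_{J\in\calJ_l^{j,e}}\ \sum_{J'\in\calJ_{l'}^{j,e'}}[\one_{J\cap J'}V_j]_{\theta,k}^p .
\]
We call $k$ \emph{regular} if $\sup_\theta\theta^{-2\alpha}Z_\theta(k)<\infty$ for some $\alpha>p\delta$. Applying this on each interval $[2^i,2^{i+1})$ defines regularity for all $k>0$.

\begin{lemma}\label{lem:dim}
The irregular $k$ form a Borel set of Hausdorff dimension at most $p\delta$.
\end{lemma}
\begin{proof}
Each $Z_\theta$ is a step function, and it is enough to test rational $\alpha$, so the set is Borel. By~\eqref{eq:orth}, $\sum_{k_\theta}Z_\theta(k_\theta)\les1$. Hence $\{k:Z_\theta(k)>\theta^{2\alpha}\}$ is covered by $O(\theta^{-2\alpha})$ intervals of length $\theta^2$. For any $\alpha>p\delta$, an irregular $k$ belongs to infinitely many of these sets. Since $\sum_\theta\theta^{-2\alpha}\theta^{2\alpha'}<\infty$ for $\alpha'>\alpha$, the dimension is at most~$\alpha$.
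\end{proof}

From now on $k$ is regular, and constants may also depend on $V$. They never depend on $j$. A \emph{half-space} means a set $\{x\cdot e>t_0\}$ with $e\in\calE$.

\begin{prop}\label{prop:back}
There is $\epsilon\in(0,1)$ such that, for every half-space $\Pi$ and all waves $w,\wt$ in a common direction $e'\in\calE$,
\[
\Big|\int_\Pi V_j\,w\wt\,dx\Big|\les\|V_j\|_p^\epsilon\,\|w\|_\calW\|\wt\|_\calW .
\]
\end{prop}
\begin{proof}
Let $W=\one_\Pi V_j$, and let $\alpha>p\delta$ be such that $Z_\theta(k)\les\theta^{2\alpha}$. Normalize the waves and work on $|t|\le T$ as before. We first show that, for $\theta<1$,
\begin{equation}\label{eq:RM}
\Big(\sum_{I\in\calP_m}[\one_IW]_{\theta,k}^p\Big)^{1/p}\les l_0^4\,\theta^{2\alpha/p},\qquad l_0=m+\lceil2\alpha\log_2(1/\theta)\rceil .
\end{equation}
Each $I$ is a disjoint union of slabs $J'\in\calJ^{j,e'}_{l'}$, at most two for each $l'\le l_0$, and of a remainder on which $\int|V_j|^p\les2^{-l_0}$. The same holds for $\Pi$, with slabs $J\in\calJ_l^{j,e}$. Different $I$ use different $J'$. Thus the intersections $J\cap J'$ with given $l,l'$ contribute $\les(l_0^4Z_\theta(k))^{1/p}$ to the left-hand side of~\eqref{eq:RM}. There are $O(l_0^2)$ pairs $(l,l')$. By~\eqref{eq:orth} the remainders contribute $\les(2^{m-l_0})^{1/p}\le\theta^{2\alpha/p}$. This proves~\eqref{eq:RM}.

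Now expand $\int Ww\wt$ by~\eqref{eq:tel} and the decomposition into cubes. The terms with $\theta=1$ sum to $O(\|W\|_p)$ by Lemma~\ref{lem:bil}. For $\theta<1$ put $F_{I,\nu}=P_{\theta,k_\theta,\nu}(\one_IW)$. By the Fourier support property above,
\[
\int\one_IW\,a_{I,\tau}\at_{I,\tau'}=\int F_{I,\nu}\,a_{I,\tau}\at_{I,\tau'}
\]
for the appropriate $\nu$. The terms with given $m,\theta$ therefore sum to at most a constant times
\[
\Big(\sum_{I,\nu}\|\gamma_{I,\theta}^{-1}F_{I,\nu}\|_p^p\Big)^{1/p}G_\theta^*(p').
\]
The kernel of $P_{\theta,k_\theta,\nu}$ decays rapidly at scale $\theta^{-2}$, so $\|\gamma_{I,\theta}^{-1/\epsilon}F_{I,\nu}\|_p\les_\epsilon\|\one_IW\|_p$. There are $O(\theta^{-n})$ values of $\nu$. By H\"older's inequality and~\eqref{eq:RM}, the first factor is
\[
\les\big(l_0^4\,\theta^{2\alpha/p}\big)^{1-\epsilon}\big(\theta^{-n/p}\|W\|_p\big)^\epsilon .
\]
Choose $\epsilon$ so small that $2\alpha(1-\epsilon)-n\epsilon>2p\delta$. By Lemma~\ref{lem:bil}, the sum over $m$ is then bounded by $\|W\|_p^\epsilon$ times a positive power of $\theta$. Sum over $\theta$ and let $T\to\infty$.
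\end{proof}

\section{The perturbed resolvent}\label{sec:perturb}

We prove Theorem~\ref{thm:main} by way of an a priori estimate at the real energy $k^2$, for compactly supported functions. The sources are measured in the translation invariant space
\[
X=L^{r'}+L^{2_*}+Y,\qquad\|f\|_Y=\|f\|_2+\max_{e\in\calE}\|f\|_{L^1_tL^2_y}.
\]
If $f$ is supported in a ball of radius $R\ge1$, then $\|f\|_Y\les R^{1/2}\|f\|_2$.

Let $v\in H^1$ have compact support, and suppose that $g=(-\Delta-k^2)v$ lies in $X+L^s$. For $e\in\calE$, with $D_t=-i\partial_t$, put
\begin{equation}\label{eq:z}
z_e=\tfrac12\chi(v+\omega^{-1}D_tv),\qquad\text{so that}\qquad(D_t-\omega)z_e=\tfrac12\omega^{-1}\chi g,
\end{equation}
and $\chi v=z_e+z_{-e}$. By Bernstein's inequality $\chi g\in L^1_tL^2_y$. Hence $z_e$ is an absolutely continuous $L^2_y$-valued function of $t$ with compact support, and
\[
N=N(v)=\max_{e\in\calE}\sup_t\|z_e(t)\|_2+\|g\|_{X+L^s}
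\]
is finite. A \emph{remainder} is a function of norm $O(N)$ in $L^2\cap L^{2^*}$, and thus also in $L^{s'}$ and $L^r$. By~\eqref{eq:exp}, $b(D)g$ is a remainder if $b$ is tame or a symbol of order $-2$.

Choose finitely many real $\phi_i\in C_c^\infty(\R^d)$ whose sum is $1$ near the sphere $|\xi|=k$. We take $\phi_i$ to be supported in the ball $\Gamma_i$ of radius $k/100$ around a point $k\vartheta_i$ of the sphere. Say that $e\in\calE$ is \emph{adapted} to a unit vector $\vartheta$ if $|e\cdot\vartheta|\ge0.69$. Any two unit vectors have a common adapted $e$, as one sees by bisecting the acute angle between the lines they span. If $e$ is adapted to $\vartheta_i$, then $\Gamma_i$ lies in $\{\eta\in\Ball\}$ and on one side of $\{\xi_1=0\}$.

Suppose $\Gamma_i$ lies on the positive side and $\phi\in C_c^\infty$ is supported in $\Gamma_i$. Then
\[
\phi(D)v=\phi(D)(z_e+z_{-e}),\qquad(D_t-\omega)\phi(D)v=\Big(\frac\phi{\xi_1+\omega}\Big)(D)g .
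\]
So $\phi(D)v$ is a wave in the direction $e$ of norm $O(N)$. If $\Gamma_i$ lies on the negative side, the same is true of $\overline{\phi(D)v}$. With $v_i=\phi_i(D)v$, the difference $v-\sum_iv_i$ is a remainder. Lemma~\ref{lem:str} therefore gives
\begin{equation}\label{eq:N}
\|v\|_r+\|v\|_{2^*}+\|v\|_{B^*}\les N .
\end{equation}

The two bilinear estimates combine into a bound for the commutator of $V_j$ with a Fourier multiplier.

\begin{lemma}\label{lem:comm}
Let $M\in C_c^\infty(\R^d)$ be real-valued. For every half-space $\Pi$,
\[
\Big|\Im\int_\Pi V_j\,M(D)v\cdot\bar v\,dx\Big|\les_M\|V_j\|_p^\epsilon N^2 .
\]
\end{lemma}
\begin{proof}
Let $W=\one_\Pi V_j$. Since $\frac1p+\frac1r+\frac1{s'}=1$, a term in which one factor is a remainder is $O(\|W\|_pN^2)$. It thus suffices to bound
\begin{equation}\label{eq:il}
\int W\big(M(D)v_i\cdot\overline{v_l}-v_i\cdot\overline{M(D)v_l}\big)\,dx
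\end{equation}
for each $i,l$. Use coordinates given by some $e'\in\calE$ adapted to $\vartheta_i$ and $\vartheta_l$, with $\Gamma_i$ on the positive side. If $\Gamma_l$ is on the negative side, then Proposition~\ref{prop:back} applies to both terms in~\eqref{eq:il}.

If $\Gamma_l$ is on the positive side, put $\mu(\eta)=\chi(\eta)M(\omega(\eta),\eta)$. The function $(M-\mu)\phi_i$ vanishes on the sphere, so it is a $C_c^\infty$ multiple of $|\xi|^2-k^2$. The same holds with $\phi_l$. Up to remainders we may therefore replace $M(D)$ by $\mu(D_y)$. Let $K$ be the convolution kernel of $\mu(D_y)$. As $\mu$ is real, the bracket in~\eqref{eq:il} becomes
\[
\int K(y')\big[F_{y'}(t,y)-F_{y'}(t,y+y')\big]\,dy',\qquad F_{y'}(t,y)=v_i(t,y-y')\overline{v_l(t,y)} .
\]
By Proposition~\ref{prop:null}, its $L^{p'}$ norm is $\les N^2\int|y'||K(y')|\,dy'$.
\end{proof}

We can now treat the small part of the potential.

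\begin{lemma}\label{lem:small}
Let $V'=V_j+V''$, where $\|V_j\|_p^\epsilon+\|V''\|_{d/2}\le\kappa$ and $\kappa$ is sufficiently small. Let $v\in H^1$ have compact support and $(-\Delta+V'-k^2)v=f\in X$. Then
\begin{equation}\label{eq:small}
N(v)\les\|f\|_X .
\end{equation}
If $f=f_0+f_1$ with $f_0$ supported in $\{|x|\le R\}$, then for every $e\in\calE$
\begin{equation}\label{eq:far}
\sup_{|t|>R}\|z_e(t)\|_2^2\les\big(\kappa N(v)+\|f_1\|_X\big)N(v).
\end{equation}
The constants are independent of $\kappa$, $V'$ and $R$.
\end{lemma}
\begin{proof}
One has $g=f-V_jv-V''v$, and by~\eqref{eq:N}
\[
\|V_jv\|_s+\|V''v\|_{2_*}\les\kappa N .
\]
By \eqref{eq:z}, the derivative of $\|\omega^{1/2}z_e(t)\|_2^2$ is $\Im\int\chi z_e\,\bar g\,dy$. If $\Pi$ is either of the two half-spaces bounded by $\{t=t_0\}$, it follows that
\begin{equation}\label{eq:flux}
\|z_e(t_0)\|_2^2\les\Big|\Im\int_\Pi\chi z_e\,\bar g\,dx\Big| .
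\end{equation}
Let $\psi\in C_c^\infty(\R^d)$ be real and equal to $1$ near the sphere. Then $\chi z_e=M(D)v+b(D)g$ with
\[
M=\frac{\chi^2\psi\,(\xi_1+\omega)}{2\omega},\qquad b=\frac{\chi^2(1-\psi)}{2\omega(\xi_1-\omega)} .
\]
Here $M\in C_c^\infty$ is real and $b$ is tame. Thus $\chi z_e$ is $O(N)$ in $L^r$, in $L^{2^*}$ and in $L^\infty_tL^2_y$. In~\eqref{eq:flux}, the source $f$ therefore contributes $O(\|f\|_XN)$, and $V''v$ contributes $O(\kappa N^2)$. So does $V_jv$, by Lemma~\ref{lem:comm} and because $b(D)g$ is a remainder. Altogether $N^2\les\|f\|_X^2+\|f\|_XN+\kappa N^2$, which gives~\eqref{eq:small}. For~\eqref{eq:far}, choose the half-space which does not meet the support of $f_0$.
\end{proof}

The next lemma removes the smallness assumption. It uses no unique continuation theorem.

\begin{lemma}\label{lem:large}
Suppose that $k$ is regular and $k^2$ is not an eigenvalue of $H$. Then $N(v)\les\|(H-k^2)v\|_X$ for all compactly supported $v\in H^1$ for which the right-hand side is finite.
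\end{lemma}
\begin{proof}
Given a small $\kappa$, to be fixed below, write $V=V'+V^0$ with $V'$ as in Lemma~\ref{lem:small} and $V^0$ bounded and supported in $\{|x|\le R_0\}$. Suppose the assertion fails. Then there are $v^{(m)}$ with $N(v^{(m)})=1$ and $f^{(m)}=(H-k^2)v^{(m)}\to0$ in $X$. By~\eqref{eq:small}, $\|v^{(m)}\|_{L^2(|x|\le R_0)}$ is bounded below for large $m$.

The potential $V$ is infinitesimally form bounded and $X\subset H^{-1}$. Testing the equation against $v^{(m)}$ times the square of a cut-off gives
\begin{equation}\label{eq:cac}
\|\nabla v^{(m)}\|_{L^2(\Omega)}\les\|v^{(m)}\|_{L^2(\Omega')}+\|f^{(m)}\|_X ,
\end{equation}
where $\Omega$ is any ball or annulus and $\Omega'$ is its $1$-neighborhood. By \eqref{eq:N} and Rellich's theorem, a subsequence converges in $L^2_{\rm loc}$, and weakly in $H^1_{\rm loc}$, to some $v\ne0$ with $(-\Delta+V-k^2)v=0$. We claim that $v\in L^2$. Then \eqref{eq:cac} implies $v\in H^1$, so that $k^2$ is an eigenvalue, a contradiction.

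Let $A_R=\{R/4<|x|<2R\}$ for large $R$. Let $\zeta_R=\zeta(\cdot/R)$, where $\zeta$ is smooth, vanishes for $|x|\le\frac12$, and equals $1$ for $|x|\ge1$. The function $u=\zeta_Rv^{(m)}$ satisfies
\[
(-\Delta+V'-k^2)u=-[\Delta,\zeta_R]v^{(m)}+\zeta_Rf^{(m)} .
\]
The first term on the right is supported in $\{|x|\le R\}$. By \eqref{eq:cac} and Lemma~\ref{lem:small}, as $m\to\infty$,
\[
N(u)\les R^{-\frac12}\|v\|_{L^2(A_R)}+o(1),\qquad\sup_{|t|>R}\|z_e(t)\|_2\les\sqrt\kappa\,N(u)+o(1),
\]
where $z_e$ is formed from $u$. Let $e$ be adapted to $\vartheta_i$. Then $\phi_i(D)u=\phi_i(D)(z_e+z_{-e})$, and the rapid decay of the kernel of $\phi_i(D)$ gives
\[
\sup_{|t|\ge2R}\|\phi_i(D)u(t)\|_2\les(\sqrt\kappa+R^{-1})N(u)+o(1).
\]
For each $x\in A_{16R}$ some $e$ is adapted to both $\vartheta_i$ and $x/|x|$. Hence the slabs $\{2R\le|x\cdot e|\le32R\}$ with $e$ adapted to $\vartheta_i$ cover $A_{16R}$. Also $u-\sum_i\phi_i(D)u$ is $O(N(u))$ in $L^2$, and $u=v^{(m)}$ on $A_{16R}$. Letting $m\to\infty$, we obtain
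\[
\|v\|_{L^2(A_{16R})}\le C\big(\sqrt\kappa+R^{-\frac12}\big)\|v\|_{L^2(A_R)}
\]
with $C$ independent of $\kappa$ and $R$. Fix $\kappa$ so that $C\sqrt\kappa\le\frac14$. For large $R$ the norms then decay geometrically, and $v\in L^2$.
\end{proof}

It remains to pass to complex energies, which is done by localizing at scale $\eps^{-1}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\calS$ consist of the positive eigenvalues of $H$ and the squares of the irregular $k$. The eigenvalues are countable, so $\dim\calS\le p\delta$ by Lemma~\ref{lem:dim}. Let $E=k^2\notin\calS$ and $0<\eps\le1$. Denote by $\|f\|$ the norm of $f$ in $L^{r'}+L^{2_*}+B\subset H^{-1}$. The function $u=R_V(E\pm i\eps)f$ lies in $H^1$, so
\[
\mathcal N=\|u\|_r+\|u\|_{2^*}+\|u\|_{B^*}<\infty .
\]
Pairing the equation with $u$ gives $\eps\|u\|_2^2\le|\langle f,u\rangle|$ and $\|\nabla u\|_2^2\les\|u\|_2^2+|\langle f,u\rangle|$. Therefore
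\begin{equation}\label{eq:eps}
\eps\|u\|_{H^1}^2\les\|f\|\,\mathcal N .
\end{equation}
Let $\{\psi_Q\}$ be a smooth partition of unity associated with a grid of cubes of side $\eps^{-1}$. Then
\[
(H-E)(\psi_Qu)=\psi_Qf\pm i\eps\psi_Qu-[\Delta,\psi_Q]u .
\]
The last two terms have $Y$ norm $\les\eps^{1/2}\|u\|_{H^1(\operatorname{supp}\psi_Q)}$. Moreover $\sum_Q\|\psi_Qf\|_X^2\les\|f\|^2$. For the Lebesgue components of $f$ this holds because $r',2_*\le2$. For the component in $B$, apply Minkowski's inequality to its restrictions to the sets $D_j$. Lemma~\ref{lem:large} and~\eqref{eq:eps} now give
\[
\sum_QN(\psi_Qu)^2\les\|f\|^2+\|f\|\,\mathcal N .
\]
By \eqref{eq:N}, the left-hand side controls $\|u\|_r^2$ and $\|u\|_{2^*}^2$, as well as $R^{-1}\|u\|_{L^2(|x|<R)}^2$ for $1\le R\le\eps^{-1}$. For $R\ge\eps^{-1}$ the last quantity is controlled by~\eqref{eq:eps}. Thus $\mathcal N^2\les\|f\|^2+\|f\|\mathcal N$, and $\mathcal N\les\|f\|$ uniformly in $\eps$. This implies~\eqref{eq:main} for $r\le q\le2^*$.

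The singular part of the spectral measure of $f\in B$ is carried by the set where $\Im\langle R_V(E+i\eps)f,f\rangle\to\infty$ as $\eps\downarrow0$. In $(0,\infty)$ this set is contained in $\calS$. Since $B$ is dense in $L^2$, the last assertion follows.
\end{proof}

\section{Failure of the resolvent bound}\label{sec:ex}

Both examples in Proposition~\ref{prop:ex} are sums $V=\sum_iV_{L_i}$, where $L_i\to\infty$ rapidly and $V_L$ is supported in $\{L/2<|x|<20L\}$. Suppose that for infinitely many $L=L_i$ there is a nonzero $u\in C_c^\infty$, supported in this annulus, with
\begin{equation}\label{eq:quasi}
\|(-\Delta+V_L-E)u\|_2=o(L^{-1})\|u\|_2 .
\end{equation}
Then \eqref{eq:LA} fails at $E$. Indeed, $\|(H-E-iL^{-2})u\|_B=o(L^{-1/2})\|u\|_2$, whereas $\|u\|_{B^*}\gtrsim L^{-1/2}\|u\|_2$.

Write $\Lambda=\log L$. The transverse profile will come from the harmonic oscillator
\[
U_b(y)=b^{-4}|y|^2-nb^{-2},\qquad\Psi_b(y)=e^{-|y|^2/2b^2},\qquad(-\Delta_y+U_b)\Psi_b=0 .
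\]
Cutting off $\Psi_b$ where $|y|\asymp\Lambda b$ causes errors smaller than any power of $L$. For the first example we superpose Wigner--von Neumann oscillations inside a waveguide, in the spirit of \cite{IJ}, \cite{FS} and~\cite{KR}.

\begin{proof}[Proof of Proposition~\ref{prop:ex}, part 1]
Put
\[
b^2=L^{\frac1{1+\delta}}\Lambda^{2p+d},\qquad N=\lfloor L^2b^{-4}\rfloor,\qquad k_j=1+j/N\quad(1\le j\le N).
\]
Then $N=L^{\frac{2\delta}{1+\delta}+o(1)}$, and $\frac{2\delta}{1+\delta}<\frac12$. For $|t|\le L$ let
\[
A(t)=e^{-\Lambda^2t^2/L^2},\qquad c_j=-4k_jA'/A,\qquad W(t)=\sum_jc_j(t)\sin(2k_jt+2\varphi_j).
\]
Here $|c_j|\les\Lambda^2/L$. By Khintchine's inequality we can choose $\varphi_j\in\{0,\frac\pi2\}$ so that
\[
\int_{-L}^L|W|^p\,dt\les L(\Lambda^2\sqrt N/L)^p\le L(\Lambda^2b^{-2})^p .
\]
Let $\Theta$ be smooth, supported in the unit ball, and equal to $1$ on the ball of radius $\frac12$. Define
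\[
V_L=\big(U_b(y)+W(t)\big)\,\Theta\big(t/L,\,y/(\Lambda b)\big).
\]
Then $\|V_L\|_\infty\to0$ and $\|V_L\|_p^p\les(\Lambda^2b^{-2})^pL(\Lambda b)^n\le\Lambda^{-1}$.

Fix $j$ and let $u_0=A\cos(k_jt+\varphi_j)$. In $(-\partial_t^2+W-k_j^2)u_0$, the term $2k_jA'\sin(k_jt+\varphi_j)$ cancels, by the choice of $c_j$. What remains is $-A''\cos(k_jt+\varphi_j)$ and a sum of terms $\frac12c_iA\sin(\mu t+{\rm const})$, where $\mu=2k_i+k_j$, or $\mu=2k_i-k_j$ with $i\ne j$. Divide each of these terms by $k_j^2-\mu^2=-4k_i(k_i\pm k_j)$ and let $u_1$ be the sum. Since $\sum|k_j^2-\mu^2|^{-1}\les N\Lambda$ and $|W|\les N\Lambda^2/L$, we get
\[
|u_1|\les N\Lambda^3L^{-1}A,\qquad|(-\partial_t^2+W-k_j^2)(u_0+u_1)|\les N^2\Lambda^5L^{-2}A=o(L^{-1})A .
\]
Hence $u=(u_0+u_1)(t)\Psi_b(y)\Theta(2t/L,2y/(\Lambda b))$ satisfies~\eqref{eq:quasi} for $E=k^2$ whenever $|k-k_j|\le(L\Lambda)^{-1}$. Translate $V_L$ and $u$ by $10L$ in the $t$ direction.

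It follows that \eqref{eq:LA} fails at $k^2$ if, for infinitely many $L=L_i$, the number $k$ is within $(L\Lambda)^{-1}$ of one of the $N$ equally spaced points $k_j$. If $L_i$ grows fast enough, the set of such $k$ has dimension at least $\lim\log N/\log L=\frac{2\delta}{1+\delta}$, see \cite{Fa}, Example~4.7.
\end{proof}

In the second example the waveguide is bent into a ring, so that no reflection is needed.

\begin{proof}[Proof of Proposition~\ref{prop:ex}, part 2]
Use polar coordinates $(\varrho,\varphi)$ in the first two variables, and put $y=(\varrho-L,x_3,\dots,x_d)\in\R^n$ and $b=L^{1/3}$. On functions $\varrho^{-1/2}e^{i\ell\varphi}F(y)$ the operator $-\Delta$ acts as $-\Delta_y+(\ell^2-\frac14)\varrho^{-2}$ on $F$. Let $E_\ell=(\ell^2-\frac14)L^{-2}$ stay bounded. For $|y|\le\Lambda b$,
\[
U_b(y)+(\ell^2-\tfrac14)\varrho^{-2}=U_b(y-E_\ell b\,e_1)+\lambda_\ell+O(\Lambda^2L^{-4/3}),
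\]
where $\lambda_\ell=E_\ell-E_\ell^2b^{-2}$ and $e_1$ is the first coordinate vector of $\R^n$. Taking for $F$ a cut-off of $\Psi_b(y-E_\ell be_1)$, we obtain~\eqref{eq:quasi} at the energy $\lambda_\ell$ for the potential $U_b(y)$ cut off to $|y|\le\Lambda b$.

Let $V_L$ be a sum of disjoint rings of this kind, indexed by $0\le j\le\Lambda^2$. The $j$th ring is translated by $3j\Lambda b$ in $x_3$, and carries $U_b+j/(L\Lambda)$ in place of $U_b$. Near a fixed $E>0$, consecutive $\lambda_\ell$ differ by $O(L^{-1})$. So for all large $L$ there are $\ell,j$ with $|E-\lambda_\ell-j/(L\Lambda)|\le(L\Lambda)^{-1}$, and \eqref{eq:quasi} holds. Finally, $\|V_L\|_\infty\to0$ and
\[
\|V_L\|_p^p\les\Lambda^2(\Lambda^2b^{-2})^pL(\Lambda b)^n=\Lambda^{2p+n+2}L^{(d+2-2p)/3},
\]
which tends to zero because $p>\frac{d+2}2$.
\end{proof}

\end{document}
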